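\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cube-root concentration in Hammersley percolation with random weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Hammersley's percolation model with i.i.d.\ weights has the Kardar--Parisi--Zhang exponents, in every direction, for every weight distribution whose hazard rate is bounded above and below. Precisely, the passage time $T_n$ to distance $n$ satisfies
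\[
\P\left(|T_n-\mu n|\geq \lambda n^{1/3}(\log n)^C\right)\leq Ce^{-\lambda^c}
\quad\text{and}\quad \Var T_n\geq n^{2/3}(\log n)^{-C}.
\]
Up to powers of $\log n$, the quantity $\mu n-\E T_n$ has order $n^{1/3}$ and geodesics wander by $n^{2/3}$. No exact solution is known for these weights, and the proof uses no invariant measure.
\end{abstract}

\section{Introduction}

\subsection{The model}

Let $\omega$ be a Poisson process of intensity one on $\mathbb{R}^2$ whose points carry i.i.d.\ positive weights with density $\rho$. Write $x\prec y$ if $x_1<y_1$ and $x_2<y_2$. A \emph{chain} from $x$ to $y$ is a sequence $x\prec p^1\prec\dots\prec p^k\prec y$ with each $p^i$ in $\omega$. The passage time $T(x,y)$ is the largest total weight of such a chain. The maximizer is almost surely unique. We call it the \emph{geodesic}, and identify it with the polygonal path through $x,p^1,\dots,p^k,y$. The model with equal weights is due to Hammersley \cite{H}, and the weighted one was studied by Cator and Pimentel \cite{CP1,CP2}. It is the continuum counterpart of planar first-passage percolation with a sparse set of fast edges, with $T$ in the role of the time saved (compare \cite{BGT}).

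Put $\la v\ra=\sqrt{v_1v_2}$ and $T_r=T(0,(r,r))$. The maps $(x_1,x_2)\mapsto(ax_1,x_2/a)$ preserve both order and area, so $T(x,y)$ has the law of $T_{\la y-x\ra}$. Results on $T_r$ therefore cover all directions. The function $m(r)=\E T_r$ is superadditive, and we set $\mu=\lim m(r)/r=\sup m(r)/r$.

Planar passage times are expected to fluctuate on the scale $n^{1/3}$, and geodesics on the scale $n^{2/3}$, for all light-tailed weights. When the weights are equal, this was proved through exact formulas by Baik--Deift--Johansson \cite{BDJ} and Johansson \cite{J}. Cator--Groeneboom \cite{CG} gave a second proof of the exponent $1/3$ using an explicit invariant measure. Neither tool is available for general weights, for which \cite{CP1} gives concentration on the diffusive scale.

The situation in first-passage percolation is similar. Kesten \cite{K} proved diffusive concentration, and Benjamini--Kalai--Schramm \cite{BKS} saved a logarithm in the variance. Bena\"im--Rossignol \cite{BR} and then Damron--Hanson--Sosoe \cite{DHS} obtained exponential tails on the scale $(n/\log n)^{1/2}$. For rotationally invariant models, Basu--Sidoravicius--Sly \cite{BSS} and Armstrong--Bou-Rabee \cite{AB} recently reached $n^{1/2-\epsilon}$. In the other direction, Newman--Piza \cite{NP} obtained the exponent $1/8$ under a curvature assumption.

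The preprint \cite{S} discusses two drafts that propose bounds of order $n^{1/3}$ for a Riemannian first-passage model. We know these drafts only through that report, use nothing from them, and cannot say how far their method overlaps with ours. The title of one of them suggested comparing passage times from two sources.

In this paper we identify both exponents of the weighted Hammersley model, with matching upper and lower bounds, for an infinite-dimensional class of weight distributions.

\subsection{Main result}

Let $\bar F(w)=\int_w^\infty\rho$. We use the two assumptions
\begin{equation}\label{eq:low}
\rho(w)\geq c_0\bar F(w)\quad\text{for all }w>0
\end{equation}
and
\begin{equation}\label{eq:up}
\rho(w)\leq C_0\bar F(w)\quad\text{for all }w>0,
\end{equation}
where $c_0,C_0\in(0,\infty)$. Both hold for exponential weights, and for any density comparable to an exponential one. The first also holds for uniform weights on $[0,1]$. Let $W_n$ be the maximum of $|z_1-z_2|$ over points $z$ of the geodesic from $0$ to $(n,n)$.

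\begin{thm}\label{thm:main}
Under \eqref{eq:low}, there exist $c,C>0$ such that for all large $n$,
\begin{equation}\label{eq:conc}
\P\left(|T_n-\mu n|\geq\lambda n^{1/3}(\log n)^C\right)\leq Ce^{-\lambda^c}\quad\text{for }\lambda\geq0,
\end{equation}
\begin{equation}\label{eq:wander}
\P\left(W_n\geq n^{2/3}(\log n)^C\right)\leq e^{-(\log n)^2}.
\end{equation}
Under \eqref{eq:low} and \eqref{eq:up}, there exists $C$ such that for all large $n$, each of the ratios
\begin{equation}\label{eq:ratios}
\frac{\Var T_n}{n^{2/3}},\qquad \frac{\mu n-\E T_n}{n^{1/3}},\qquad \frac{\E W_n}{n^{2/3}}
\end{equation}
lies between $(\log n)^{-C}$ and $(\log n)^C$.
\end{thm}

\begin{remark}
The theorem does not settle the corresponding problem for undirected first-passage percolation on $\mathbb{Z}^2$. Our proof uses the continuous symmetries of $\omega$, and its lower bound uses the orientation of paths (Lemma~\ref{lem:sign}). The logarithmic factors should not be present.
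\end{remark}

\subsection{Outline of the proof}

We differentiate the covariance of two passage times as the endpoints of one are translated. The derivative can be expressed by sweeping one extra Poisson point across the plane. As the point moves, the two passage times trace a closed curve in $\mathbb{R}^2$, and the derivative is minus the expected signed area of that curve (Section~\ref{sec:formula}). A stretch shared by the two geodesics contributes no area, because there both passage times change by the same amount. Only the places where the geodesics merge or split remain. Section~\ref{sec:forks} shows that they contribute order one, up to logarithms.

Consequently the variance $\sigma^2$ is controlled by the distance $W$ over which parallel geodesics can meet: $\sigma^2\lesssim W$. Curvature gives $W^2/n\lesssim\sigma$, and so $\sigma\lesssim n^{1/3}$ (Section~\ref{sec:upper}). The contribution of a merge has a definite sign, and this gives the lower bound (Section~\ref{sec:lower}).

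Identities that relate a variance to the displacement of a geodesic or polymer are central in the stationary solvable setting; see \cite{CG}, and \cite{GK} for a derivation by integration by parts. In those works the integration acts on explicit initial data. Here it acts on the environment itself.

\subsection{Preliminary results}

We assume \eqref{eq:low} from now on. Constants $c,C$ depend only on $\rho$ and may change from line to line. The \emph{Mecke formula} \cite[Theorem~4.4]{LP} states that the expectation of a sum over $k$-tuples of distinct points of $\omega$ equals the integral, over $k$ positions and $k$ weights, of the expected summand in the configuration with those points added.

By \eqref{eq:low}, $\bar F(w)\leq e^{-c_0w}$. The expected number of chains of $k$ points in a square of side $r$ is $r^{2k}/(k!)^2$. Hence $\E e^{c_0T_r/2}\leq e^{Cr}$, so $\mu<\infty$ and
\begin{equation}\label{eq:crude}
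\|T_r\|_p\leq C(r+p)\quad\text{for }p\geq1.
\end{equation}
For $r'\leq r$, thinning $\omega$ gives $m(r')\geq(r'/r)^2m(r)$. Together with superadditivity, this yields
\begin{equation}\label{eq:m}
c(r-r')\one_{\{r-r'\geq1\}}\leq m(r)-m(r')\leq2\mu(r-r').
\end{equation}

Say that $a$ is \emph{northwest} of $a'$ if $a_1\leq a'_1$ and $a_2\geq a'_2$. Suppose that $a$ is northwest of $a'$, that $b$ is northwest of $b'$, and that $a,a'\prec b,b'$. The geodesics from $a$ to $b'$ and from $a'$ to $b$ then intersect. Exchanging their tails gives the quadrangle inequality
\begin{equation}\label{eq:quad}
T(a,b)+T(a',b')\geq T(a,b')+T(a',b).
\end{equation}

The next lemma is a simple case of the principle, due to Alexander \cite{A}, that concentration controls the convergence of the mean. It holds for any weight law with an exponential moment.

\begin{lma}\label{lem:mean}
Suppose that for each $r\geq1$, the maximum of any collection of at most $3r$ variables distributed as $T_{r+1}$ has mean at most $m(r)+\Delta(r)$. Then
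\[
\mu r-m(r)\leq\sum_{j\geq0}2^{-j}\Delta(2^jr)\quad\text{for }r\geq1.
\]
\end{lma}

\begin{proof}
Divide the antidiagonal of $[0,2r]^2$ into at most $3r$ segments of horizontal extent at most one. The geodesic crosses one of them. Each of its two parts lies in a rectangle of area $(r+1)^2$ determined by that segment. So $m(2r)\leq2m(r)+2\Delta(r)$. Now iterate.
\end{proof}

Last, we need to know that geodesics have short steps. The proof follows Newman's straightness argument \cite{N} and is in the appendix. Put $\Lambda=[-3n,3n]^2$.

\begin{prop}\label{prop:steps}
Let $n$ be large, $s\geq(\log n)^2$ and $K=s^{10}$. There is an event $\mathcal{G}$ with $\P(\mathcal{G}^c)\leq Cn^8e^{-cs}$ on which the following holds, for $\omega$ and for any configuration made by adding at most two points of weight at most $s$.

Let $a\prec b$ be in $\Lambda$, with the ratio of the coordinates of $b-a$ in $[1/2,2]$. Let $x\prec z$ lie on the geodesic from $a$ to $b$, and put $v=z-x$. Then:
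\begin{enumerate}
\item $\|v\|_\infty\leq K$ if $x$ and $z$ are consecutive vertices of the polygon;
\item $\|v\|_\infty+T(x,z)\leq K+C\min\{v_1,v_2\}$ in all cases.
\end{enumerate}
\end{prop}

\section{Setup for the proof}

Throughout, $e=(1,-1)$. Theorem~\ref{thm:main} will follow from a moment bound and from a lower bound for two sources.

\begin{thm}\label{thm:moments}
There exists $C$ such that for all large $n$ and all integers $k\geq1$,
\begin{equation}\label{eq:moments}
\sup_{r\leq n}\|T_r-m(r)\|_{2k}\leq(k\log n)^Cn^{1/3}.
\end{equation}
Moreover,
\begin{equation}\label{eq:varW}
\Var T_n\leq(\log n)^C(1+\E W_n).
\end{equation}
\end{thm}

\begin{thm}\label{thm:two}
Assume also \eqref{eq:up}, and put $D=T(ye,(n,n))-T(-ye,(n,n))$. There exists $C$ such that for all large $n$,
\[
\Var D\geq y(\log n)^{-C}\quad\text{whenever }(\log n)^C\leq y\leq n^{2/3}(\log n)^{-C}.
\]
\end{thm}

\subsection{Theorems \ref{thm:moments} and \ref{thm:two} imply Theorem \ref{thm:main}}

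We first use Theorem~\ref{thm:moments} alone. The maximum of $N$ variables with the law of $X$ has mean at most $N^{1/2k}\|X\|_{2k}$. So \eqref{eq:moments}, with $k$ of order $\log r$, and Lemma~\ref{lem:mean} give
\[
0\leq\mu r-m(r)\leq C(1+r)^{1/3}(\log(2+r))^C.
\]
Markov's inequality, with $k$ a small power of $\lambda$, now proves \eqref{eq:conc}.

Next take $k=\lceil(\log n)^2\rceil$ and a union bound over endpoints in a grid of mesh $1/n$. Rounding $x,y\in\Lambda$ to this grid, inward or outward, changes $\la y-x\ra$ by at most a constant. We obtain $S=n^{1/3}(\log n)^C$ such that $|m(r)-\mu r|\leq S$ for $r\leq6n$, and such that the event
\begin{equation}\label{eq:H}
\mathcal{H}=\left\{|T(x,y)-\mu\la y-x\ra|\leq S\text{ for all }x\prec y\text{ in }\Lambda\right\}
\end{equation}
has $\P(\mathcal{H}^c)\leq e^{-(\log n)^2}$.

Put $b=(n,n)$. If $z=(t+w,t-w)$ lies on the geodesic from $0$ to $b$ and is not a vertex, then $T_n=T(0,z)+T(z,b)$. Also $\la z\ra+\la b-z\ra\leq n-w^2/(2n)$. On $\mathcal{H}$ this forces $\mu w^2\leq6nS$, which proves \eqref{eq:wander}. All the upper bounds in \eqref{eq:ratios} follow.

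We turn to the lower bounds. Given a large $r$, put $y=r^{2/3}(\log r)^{-C'}$ and $n=\sqrt{r^2+y^2}$, where $C'$ is a large constant. Both terms in $D$ have the law of $T_r$. Hence $\Var T_r\geq\frac14\Var D$, and Theorem~\ref{thm:two} bounds the first ratio from below. The bound for the third ratio then follows from \eqref{eq:varW}.

For the second ratio, use
\[
T(-b,b)\geq\max_\pm\left[T(-b,\pm ye)+T(\pm ye,b)\right].
\]
The two brackets have mean $2m(r)$. Their difference is $D$ plus an independent centered variable. Therefore $2\mu n\geq2m(r)+\frac12\E|D|$. Since $|D|\leq2S$ on $\mathcal{H}$, we have $\E|D|\geq(\Var D-1)/(2S)$, and so
\[
\mu r-m(r)\geq\frac{y(\log n)^{-C}-1}{8S}-\frac{\mu y^2}{2r}.
\]
If $C'$ is large enough, the first term dominates. This completes the proof of Theorem~\ref{thm:main}.

\section{The covariance formula}\label{sec:formula}

Fix $a\prec b$ and $a'\prec b'$, and put
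\[
G=T(a,b),\qquad H=T(a',b'),\qquad H_h=T(a'+he,b'+he).
\]
Let $R_G$ and $R_H$ be the open rectangles spanned by the endpoints of $G$ and $H$. For $p\in R_G$ define the gap
\[
\alpha(p)=G-T(a,p)-T(p,b)\geq0,
\]
and set $\alpha(p)=\infty$ for $p\notin R_G$. Define $\beta(p)$ in the same way from $H$. Adding a point of weight $u$ at $p$ changes $G$ and $H$ into
\[
G^p=G+(u-\alpha)_+,\qquad H^p=H+(u-\beta)_+.
\]

Let $p$ move along the line $\{p_1+p_2=z\}$ in the direction $e$. The pair $(\alpha,\beta)$ is piecewise constant, and equals $(\infty,\infty)$ at both ends of the line. For almost every $z$ its jumps are of the following two kinds, and we fill each one in continuously.
\begin{itemize}
\item \emph{Bulk crossings.} Here $p$ crosses the vertical or horizontal line through a point $q\in\omega$. On one side of that line $p$ and $q$ are comparable under $\prec$, and on the other side they are not. Hold $p$ at its limiting position on the first side, and subtract a penalty $t\in[0,\infty]$ from every chain that contains both $p$ and $q$. The value $t=\infty$ reproduces the second side.
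\item \emph{Side crossings.} Here $p$ crosses a side of $R_G$. Hold $p$ at its limiting position inside $R_G$, and add $t\in[0,\infty]$ to $\alpha$. Sides of $R_H$ are treated in the same way, with $\beta$. Where two sides overlap, that of $R_G$ is crossed first.
\end{itemize}
This produces a closed oriented path $\Gamma_z$ in $[0,\infty]^2$. For a polynomial $g$, define
\begin{equation}\label{eq:A}
\A_g(G,H)=\E\int dz\int_0^\infty\bar F(u)\,du\int_{\Gamma_z}\one_{\{u>\alpha\vee\beta\}}\,g'(G+u-\alpha)\,d(\alpha-\beta).
\end{equation}
When $g(x)=x$ we write $\A(G,H)$.

\begin{prop}\label{prop:formula}
The function $h\mapsto\E[g(G)H_h]$ is Lipschitz, and its right derivative at $0$ is $-\A_g(G,H)$.
\end{prop}

\begin{proof}
We have $H_h=H$ unless $\omega$ has a point in one of four strips of width $h$ along the sides of $R_H$. These strips contain one point with probability $O(h)$, and two or more with probability $O(h^2)$. All passage times have moments of every order. This gives the Lipschitz property, and we may compute the derivative by applying the Mecke formula to a single point $p$ in the strips.

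A point just beyond the right or bottom side of $R_H$ is gained, and contributes $g(G^p)(u-\beta)_+$. A point just inside the left or top side is lost, and contributes the same expression with a minus sign. The moving point enters $R_H$ through the left or top side and leaves through the other two. So the right derivative equals
\begin{equation}\label{eq:sides}
-\E\int dz\int\rho(u)\,du\int_{\text{side crossings}}g(G^p)\,dH^p.
\end{equation}

We claim that the bulk crossings contribute zero to the same integral. Consider crossings of vertical lines, and apply the Mecke formula to $q$. We obtain an integral over two added points $p,q$ with a common abscissa, against a measure that is symmetric in the two points and their weights. The penalized passage times are also symmetric in $p$ and $q$. If $p$ is below $q$ then $t$ runs from $0$ to $\infty$, and if $p$ is above $q$ it runs from $\infty$ to $0$. Thus exchanging the two points changes the sign of the integrand, and the integral vanishes. Crossings of horizontal lines cancel in the same way. We may therefore integrate over all of $\Gamma_z$ in \eqref{eq:sides}.

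For fixed $u$, put
\[
\Psi(\alpha,\beta)=\int_0^u\one_{\{u'>\beta\}}\,g(G+(u'-\alpha)_+)\,du'.
\]
Differentiating, we find
\begin{align*}
g(G^p)\,dH^p-d\Psi
&=\one_{\{u>\beta\}}\left[g(G+(u-\alpha)_+)-g(G+(\beta-\alpha)_+)\right]d(\alpha-\beta)\\
&=\left[\int_0^u\one_{\{u'>\alpha\vee\beta\}}\,g'(G+u'-\alpha)\,du'\right]d(\alpha-\beta).
\end{align*}
The integral of $d\Psi$ over $\Gamma_z$ is zero. Integrating against $\rho(u)\,du$ gives \eqref{eq:A}.
\end{proof}

At a bulk crossing, $\partial_t\alpha$ is the indicator that the best penalized chain through $p$ from $a$ to $b$ uses $q$. The same is true of $\partial_t\beta$, with $a',b'$. So $|d(\alpha-\beta)|=|dt|$ when exactly one of these two chains uses $q$, and $d(\alpha-\beta)=0$ otherwise. The sign is given by the next lemma.

\begin{lma}\label{lem:sign}
\begin{enumerate}
\item If $a\neq a'$ lie on a line of direction $e$ and $a$ is northwest of $a'$, then bulk crossings with $q\prec p$, and crossings of left and bottom sides, contribute nonnegatively to $\A(G,H)$. If instead $a'$ is northwest of $a$, they contribute nonpositively.
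\item If $b=b'$, then bulk crossings with $p\prec q$ contribute zero.
\end{enumerate}
\end{lma}

\begin{proof}
Only the parts of $\Gamma_z$ where both gaps are finite matter. During a bulk crossing, $\alpha$ and $\beta$ increase from their values at $t=0$ by $\min\{t,A\}$ and $\min\{t,B\}$, for some $A,B\geq0$. So $\alpha-\beta$ is monotone during the crossing.

Let $a$ be northwest of $a'$. If $q\prec p$, the total change in $\alpha-\beta$ is the change in $T(a',p)-T(a,p)$. This is nonnegative by \eqref{eq:quad}. Among left and bottom sides, only the left side of $R_H$ and the bottom side of $R_G$ meet the other rectangle. At the first $\beta$ decreases, and at the second $\alpha$ increases. Exchanging $a$ and $a'$ reverses these signs.

If $b=b'$ and $p\prec q$, both gaps change only through $T(p,b)$, so $A=B$.
\end{proof}

\section{Control by forks}\label{sec:forks}

We say that the geodesics of $G$ and $H$ \emph{meet} if they share a point of the configuration. A pair of points $(p,q)$ is a \emph{fork} if $p$ lies on both geodesics, and $q$ is next to $p$ on one of them and is absent from the other. Geodesics are unique, so their common points are consecutive on both. Hence there are at most four forks.

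The integral \eqref{eq:A} counts degenerate forks, in which $p$ and $q$ share a coordinate. In this section we compare these with the forks of $\omega$.

\subsection{Upper bound}

\begin{prop}\label{prop:upper}
Let $n$ be large, $1\leq k\leq n$, $s=(k\log n)^2$ and $K=s^{10}$. For $K^2\leq h\leq r\leq n$, put $b=(r,r)$ and
\[
G=T(0,b),\qquad H=T(he,b+he),\qquad g(x)=(x-m(r))^{2k-1}.
\]
Then
\[
|\A_g(G,H)|\leq K^2\,\E\left[g'(G);\text{ the geodesics meet}\right]+n^{-1}.
\]
\end{prop}

\begin{proof}
Note that $g'\geq0$. Added points range over $\Lambda$. By \eqref{eq:crude} and Cauchy--Schwarz, discarding added weights larger than $s$, or an event of probability $Cn^8e^{-cs}$, changes each integral below by at most $(Cn)^{Ck}e^{-cs}$. This is smaller than $n^{-10}K^{-2}$, and we call such errors negligible.

Every point of $R_G\cap R_H$ is at $\ell^\infty$-distance at least $h$ from all four endpoints. A side crossing contributes only if $p$, added just inside that side with weight $u$, lies on the corresponding geodesic and in the other rectangle. On $\mathcal{G}$, with $u\leq s$, part 2 of Proposition~\ref{prop:steps} puts $p$ within distance $K$ of an endpoint. So side crossings are negligible.

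Bulk crossings are of four types, according to whether $q$ is above, below, left or right of $p$. The argument is the same for each, up to a reflection, so suppose that $q$ is above $p$. For $\Delta>0$ define
\[
\delta(\Delta)=\int dx\int_{y<y'}dy\,dy'\iint\rho(u)\rho(v)\,du\,dv\;\E\left[g'(G);(p,q)\text{ is a fork}\right].
\]
Here the integrand is evaluated after adding $p=(x,y)$ with weight $u$ and $q=(x+\Delta,y')$ with weight $v$. Let $\delta(0)$ be the same integral for the limiting position $\Delta\downarrow0$. By the Mecke formula,
\begin{equation}\label{eq:mecke}
\int_0^\infty\delta(\Delta)\,d\Delta\leq4\,\E\left[g'(G);\text{ the geodesics meet}\right].
\end{equation}

\emph{Step 1: removing the penalty.} Suppose that a crossing contributes at penalty $t$, and that $q$ has weight $w$. Then $u>\alpha\vee\beta$, and exactly one of the two best chains through $p$ uses $q$. In particular $t<w$. Remove the penalty, and give $q$ the weight $v=w-t$ instead. Chains through $p$ keep their weights, and no other chain gains weight. So $(p,q)$ is a fork in the new configuration, and the first passage time there equals $G+u-\alpha$.

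Apply the Mecke formula to $q$, and use $\int_0^\infty\rho(v+t)\,dt=\bar F(v)$. The two weights are then integrated against $\bar F(u)\bar F(v)$. By \eqref{eq:low}, crossings of this type contribute at most $c_0^{-2}\delta(0)$ in absolute value.

\emph{Step 2: separating the two points.} Put $\epsilon=1/(8s^2K)$. We claim that, up to a negligible error,
\begin{equation}\label{eq:shift}
\delta(0)\leq s\,\delta(\Delta)\quad\text{for }0<\Delta<\epsilon.
\end{equation}
Fix $x,y,y'$ and $u,v\leq s$, and define the nested rectangles
\[
B_i=[x,x+i\epsilon]\times[y'-iK,y'+iK],\qquad1\leq i\leq\lfloor s\rfloor+1.
\]
The largest has area at most one. So, except on an event of probability at most $1/\lfloor s\rfloor!$, one of the frames $B_{i+1}\setminus B_i$ contains no point of $\omega$.

Fix $i$. Let $\omega'$ be obtained from $\omega$ by rotating the rectangle $[x,x+(i+1)\epsilon]\times[y'-iK,y'+iK]$ cyclically to the right by $\Delta$. Then $\omega'$ has the law of $\omega$. If the $i$-th frame is empty, this operation moves the points of $B_i$ to the right by $\Delta$ and fixes all others. Move $q$ along with them, and leave $p$ in place.

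Suppose that the frame is empty, that $\omega$ and $\omega'$ both belong to $\mathcal{G}$, and that $(p,q)$ is a fork before the move. Then $q$ is within distance $K$ of $p$. As $h\geq K^2$, none of the four endpoints lies in $B_{i+1}$. Because the frame is empty, the move preserves the order relation between any two points or endpoints whose heights differ by at most $K$.

By part 1 of Proposition~\ref{prop:steps}, the geodesics before and after the move have steps of size at most $K$. Each is thus a chain in the other configuration, so they consist of the same weighted points. It follows that $(p,q)$ is still a fork and that $G$ is unchanged. Summing over $i$ proves \eqref{eq:shift}.

Average \eqref{eq:shift} over $\Delta\in(0,\epsilon)$ and use \eqref{eq:mecke}. This bounds $\delta(0)$ by $32s^3K\,\E[g'(G);\text{ the geodesics meet}]$, up to a negligible error. Since $Cs^3K\leq K^2$ for large $n$, the proof is complete.
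\end{proof}

\subsection{Lower bound}

\begin{prop}\label{prop:lower}
Assume \eqref{eq:up}. Let $n$ be large, $s=(\log n)^3$ and $K=s^{10}$. Let $G=T(a,b)$ and $H=T(a',b)$, where $a'=a+de$ with $d\geq2K$, and both pairs of endpoints are as in Proposition~\ref{prop:steps}. Then bulk crossings with $q\prec p$ contribute at least $cK^{-3}$ to $\A(G,H)$.
\end{prop}

\begin{proof}
We first make the geodesics meet. Consider the two strips
\[
b-[0,1/K]\times[0,K]\quad\text{and}\quad b-[0,K]\times[0,1/K].
\]
With probability at least $cK^{-2}$, their union contains exactly one point of $\omega$, and that point lies in their intersection. If $\mathcal{G}$ also occurs, both geodesics use this point. Indeed, the last point of a geodesic is within distance $K$ of $b$, and if it were outside the strips we could extend the chain.

On this event let $p$ be the first common point. It is at distance at least $2K$ from $a$ and from $a'$. So its two predecessors are distinct points of $\omega$, each within distance $K$ of $p$. Let $q$ be the predecessor with the larger abscissa.

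Slide $p$ to the left until it is directly above $q$, on the side where $q\prec p$. Both initial chains to $p$ remain available, and no new chain to $p$ appears. The best continuation from $p$ to $b$ can only improve. Hence both geodesics still pass through $p$ with the same initial parts, and $(p,q)$ is still a fork. The slide has length at most $K$, so the Mecke formula gives
\begin{equation}\label{eq:slide}
cK^{-2}\leq K\int dx\int_{y'<y}dy\,dy'\iint\rho(u_0)\rho(v_0)\,\P\left((p,q)\text{ is a fork}\right)du_0\,dv_0.
\end{equation}
Here $p=(x,y)$ and $q=(x,y')$ are added in this limiting position, with weights $u_0$ and $v_0$.

Take such a fork and $t\in(0,1)$. Give $p$ the weight $u=u_0+1$, give $q$ the weight $v_0+t$, and impose the penalty $t$. Every chain through $p$ gains exactly $1$, while every other chain gains at most $t$. So $u>\alpha\vee\beta$, and exactly one of the two best chains through $p$ uses $q$. This is therefore a contributing bulk crossing.

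By Lemma~\ref{lem:sign}, all crossings with $q\prec p$ contribute nonnegatively. Their total is thus at least the integral in \eqref{eq:slide}, with $\rho(u_0)\rho(v_0)$ replaced by $\bar F(u_0+1)\int_0^1\rho(v_0+t)\,dt$. Assumption \eqref{eq:up} gives $\bar F(w+1)\geq e^{-C_0}\bar F(w)\geq c\rho(w)$. Together with \eqref{eq:low}, this shows that the new density is at least $c\rho(u_0)\rho(v_0)$.
\end{proof}

\section{Proof of Theorem \ref{thm:moments}}\label{sec:upper}

By \eqref{eq:crude} we may assume that $k\leq n$. Take $s$ and $K$ as in Proposition~\ref{prop:upper}, and put
\[
M=1\vee\sup_{r\leq n}\|T_r-m(r)\|_{2k}.
\]
If $r\leq K^2$, then $\|T_r-m(r)\|_{2k}\leq CK^2$. Suppose then that $K^2<r\leq n$. Put $b=(r,r)$, $H_h=T(he,b+he)$, $G=H_0$ and $X=G-m(r)$. Let $E_h$ be the event that the geodesics of $G$ and $H_h$ meet.

The variables $G$ and $H_r$ are independent, so
\[
\E X^{2k}=\E\left[X^{2k-1}(H_0-H_r)\right].
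\]
On $\mathcal{G}$ we have $|H_0-H_{K^2}|\leq CK^2$. Indeed, the part of either geodesic outside the other rectangle consists of an initial and a final arc, and part 2 of Proposition~\ref{prop:steps} bounds their weights. For $K^2\leq h\leq r$ we use Propositions~\ref{prop:formula} and~\ref{prop:upper}. The result is
\begin{equation}\label{eq:key}
\E X^{2k}\leq CK^2\,\E|X|^{2k-1}+(2k-1)K^2\int_0^r\E\left[X^{2k-2};E_h\right]dh+2.
\end{equation}

If $E_h$ occurs, one of the two geodesics is at horizontal distance at least $h$ from its own diagonal at the common point. So $\P(E_h)\leq2\P(W_r\geq h)$. With $k=1$ and $r=n$, inequality \eqref{eq:key} then proves \eqref{eq:varW}.

For the moments, define
\[
Q_h=T(0,b)+T(he,b+he)-T(0,b+he)-T(he,b).
\]
On $E_h$ we can exchange tails at the common point, so $Q_h\leq0$. On the other hand, \eqref{eq:m} gives
\[
\E Q_h=2m(r)-2m\left(\sqrt{r^2-h^2}\right)\geq ch^2/n\quad\text{for }\sqrt{2n}\leq h<r.
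\]
Also $\|Q_h-\E Q_h\|_{2k}\leq4M$. For $h$ in this range, H\"older's inequality yields
\[
\E\left[X^{2k-2};E_h\right]\leq\frac{\E\left[X^{2k-2}(Q_h-\E Q_h)^2\right]}{(\E Q_h)^2}\leq CM^{2k-2}\,\frac{n^2M^2}{h^4}.
\]
We use this bound for $h\geq\sqrt{2nM}$, and the bound $M^{2k-2}$ for smaller $h$. The integral in \eqref{eq:key} is then at most $CM^{2k-2}\sqrt{nM}$. Taking the supremum over $r$, we conclude that either $M\leq CK^2$ or
\[
M^2\leq CK^2M+CkK^2\sqrt{nM}.
\]
In both cases $M\leq K^3n^{1/3}$, which is \eqref{eq:moments}.

\section{Proof of Theorem \ref{thm:two}}\label{sec:lower}

Take $K=(\log n)^{30}$ as in Proposition~\ref{prop:lower}, and $S$ as in \eqref{eq:H}. Put $Y=n/(SK^4)$. It suffices to show that $\Var D\geq cyK^{-3}$ when
\begin{equation}\label{eq:range}
2K\leq y\leq Y^2/(S^2K^{10}).
\end{equation}
Note that then $y\leq Y\leq S^2$. For real $i,j$ write
\[
\tau(i,j)=T(ie,(n,n)+je),\qquad D(j)=\tau(y,j)-\tau(-y,j),\qquad Q(j)=D(j)-D(0).
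\]
Thus $D(0)=D$. By \eqref{eq:quad}, $Q$ is nondecreasing. By \eqref{eq:m},
\begin{equation}\label{eq:EQ}
\E Q(Y)=m\left(\sqrt{n^2-(Y-y)^2}\right)-m\left(\sqrt{n^2-(Y+y)^2}\right)\leq\frac{CyY}{n}=\frac{Cy}{SK^4}.
\end{equation}
For $|i|<y$ and $0\leq j\leq Y$, let $\phi(i,j)$ be the right derivative at $h=0$ of
\[
\Cov\left(D(j),\tau(i+h,j+h)\right).
\]
We will bound the quantity
\[
I=\frac1Y\int_0^Y\int_{-y}^y\phi(i,j)\,di\,dj
\]
from below and from above.

\subsection{The lower bound on $I$}

Put $G_\pm=\tau(\pm y,j)$ and $H=\tau(i,j)$, with gaps $\alpha_\pm$ and $\beta$. By Proposition~\ref{prop:formula},
\[
\phi(i,j)=\A(G_-,H)-\A(G_+,H).
\]
By Lemma~\ref{lem:sign}, all bulk crossings, and all crossings of left and bottom sides, contribute nonnegatively to this difference. When $i\geq0$, Proposition~\ref{prop:lower} shows that their total is at least $cK^{-3}$.

It remains to treat the top and right sides, where the rectangles overlap. On the top side, $p$ enters $R_{G_\pm}$ before it enters $R_H$. The resulting integrand in the difference is
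\[
\bar F(u)(u-\beta)_+\left(\one_{\{u>\alpha_-\}}-\one_{\{u>\alpha_+\}}\right).
\]
This is nonnegative, since $\alpha_-\leq\alpha_+$ on the top side by \eqref{eq:quad}.

On the right side, $p$ leaves $R_{G_\pm}$ first, and $\alpha_+\leq\alpha_-$. The integrand is
\[
-\bar F(u)\one_{\{u>\beta\}}\left[(u-\alpha_+)_+-(u-\alpha_-)_+\right]\geq-c_0^{-1}\rho(u)\left[(u-\alpha_+)_+-(u-\alpha_-)_+\right].
\]
By the Mecke formula, the right derivative of $\E Q(j)$ is the sum of two nonnegative terms. One is the expected integral of $\rho(u)[(u-\alpha_+)_+-(u-\alpha_-)_+]$ over $u$ and the right side. The other is the expected integral of $\rho(u)[(u-\alpha_-)_+-(u-\alpha_+)_+]$ over $u$ and the top side. We conclude that
\[
\phi(i,j)\geq cK^{-3}\one_{\{i\geq0\}}-c_0^{-1}\frac{d^+}{dj}\E Q(j).
\]
Integrating and using \eqref{eq:EQ}, we obtain for large $n$
\begin{equation}\label{eq:Ilow}
I\geq cyK^{-3}-Cy^2/n\geq c'yK^{-3}.
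\end{equation}

\subsection{The upper bound on $I$}

As in \eqref{eq:sides}, $\phi$ is a sum of integrals over the four sides of $R_H$. So $\phi=\phi_1+\phi_2$, where $\phi_1$ is the right derivative obtained by moving only the source of $\tau(i,j)$, and $\phi_2$ is obtained by moving only its target.

Write $\sigma^2=\Var D$ and $X(i,j)=\tau(i,j)-\E\tau(i,j)$. Let $X^*$ be the supremum of $|X(i,j)|$ over $|i|\leq y$ and $0\leq j\leq Y+1$. On $\mathcal{H}$ we have $X^*\leq2S$, and so $Q(Y)\leq CS$. By \eqref{eq:crude}, the event $\mathcal{H}^c$ contributes $O(n^{-10})$ to the expectations below. Hence \eqref{eq:EQ} gives
\begin{equation}\label{eq:small}
\E Q(Y)^2+\E\left[X^*Q(Y)\right]\leq CyK^{-4}.
\end{equation}
The source term satisfies
\[
\int_{-y}^y\phi_1(i,j)\,di=\Var D(j)\leq2\sigma^2+CyK^{-4}.
\]

For the target term, put $Z_h(j)=h^{-1}\int_j^{j+h}X(i,j')\,dj'$. By bounded convergence,
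\[
\int_0^Y\phi_2(i,j)\,dj=\lim_{h\downarrow0}\E\int_0^Y\left(D+Q(j)\right)Z_h'(j)\,dj.
\]
The part containing $D$ is at most $CS\sigma$, by Cauchy--Schwarz. In the part containing $Q$ we integrate by parts. Since $Q$ increases from $0$ and $|Z_h|\leq X^*$, this part is at most $2\E[X^*Q(Y)]$.

Combining these bounds with \eqref{eq:small} and $y\leq Y$, we find
\[
I\leq2\sigma^2+CyK^{-4}+C\,\frac{yS}{Y}\,\sigma.
\]
By \eqref{eq:range}, $yS/Y\leq\sqrt y\,K^{-5}$. So the last term is at most $\sigma^2+CyK^{-10}$. Comparing with \eqref{eq:Ilow} gives $\sigma^2\geq cyK^{-3}$ for large $n$, and the theorem is proved.

\appendix
\section{Preliminary bounds on geodesics}

Here we prove Proposition~\ref{prop:steps}.

\subsection{A diffusive estimate}

Replace each weight $w$ by $w\wedge s$, and write $\bar T$, $\bar m$, $\bar\mu$ for the resulting quantities. Then $c\leq\bar\mu\leq\mu$.

We use the inequality for self-bounding functions \cite[Theorem~6.12]{BLM}. Suppose that $Z\geq0$ is a function of independent variables, and that $Z_i$ does not depend on the $i$-th one. If $0\leq Z-Z_i\leq1$ and $\sum_i(Z-Z_i)\leq Z$, then
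\[
\log\E e^{\theta(Z-\E Z)}\leq(e^\theta-\theta-1)\,\E Z\quad\text{for all }\theta\in\mathbb{R}.
\]
Divide the plane into small cells, and discard the points in any cell that contains more than one. Deleting a point decreases $\bar T_r$ by at most $s$, and these decreases sum to at most $\bar T_r$. So the inequality applies to $\bar T_r/s$. Letting the cells shrink, we obtain
\[
\E\exp\left(\pm\frac{\bar T_r-\bar m(r)}{s\sqrt{1+r}}\right)\leq C.
\]
Lemma~\ref{lem:mean} now gives $\bar\mu r-\bar m(r)\leq Cs\sqrt{1+r}\,\log(2+r)$. Therefore
\[
\P\left(|\bar T_r-\bar\mu r|>Cs^2(1+r)^{2/3}\right)\leq Ce^{-s}.
\]

Put $\kappa=s^3$. Let $\mathcal{G}$ be the event that all weights in $\Lambda$ are at most $s$, and that
\[
|T(x,z)-\bar\mu\la z-x\ra|\leq\tfrac12\kappa(1+\la z-x\ra)^{2/3}\quad\text{for all }x\prec z\text{ in }\Lambda.
\]
A union bound over a grid of mesh $1/n$ gives $\P(\mathcal{G}^c)\leq Cn^8e^{-cs}$. On $\mathcal{G}$, even after two points of weight at most $s$ are added,
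\begin{equation}\label{eq:dev}
|T(x,z)-\bar\mu\la z-x\ra|\leq\kappa(1+\la z-x\ra)^{2/3}\quad\text{for all }x\prec z\text{ in }\Lambda.
\end{equation}

\subsection{Application to geodesics}

Consider an arc of the geodesic with displacement $v$, contained in an arc with displacement $v'$. Let $v^-$ and $v^+$ be the displacements of the two remaining pieces of the larger arc. The passage time of the larger arc exceeds the sum of the three others by at most $2s$. So \eqref{eq:dev} gives
\[
\la v'\ra-\la v^-\ra-\la v\ra-\la v^+\ra\leq C\kappa(1+\la v'\ra)^{2/3}.
\]

Put $\psi(v)=\frac12\log(v_2/v_1)$. Apply the map $(x_1,x_2)\mapsto(ax_1,x_2/a)$ that makes $v'$ diagonal. The left side becomes the sum, over the three pieces, of the arithmetic mean minus the geometric mean of the two coordinates. It is therefore at least
\[
\la v\ra\left(\cosh(\psi(v)-\psi(v'))-1\right).
\]
If $1\leq\la v\ra\leq\la v'\ra\leq2\la v\ra$, it follows that
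\[
|\psi(v)-\psi(v')|\leq C\kappa^{1/2}\la v\ra^{-1/6}.
\]

An arc with $\la v\ra\geq\kappa^3$ can be extended to the whole geodesic through nested arcs, with $\la\cdot\ra$ doubling at each step but the last. Summing the last bound along these arcs gives $|\psi(v)|\leq C$. An arc with $\la v\ra<\kappa^3$ is contained in one with $\la\cdot\ra=\kappa^3$, unless the whole geodesic is smaller than that. In all cases, using \eqref{eq:dev} again,
\[
\|v\|_\infty+T(x,z)\leq C\kappa^3+C\min\{v_1,v_2\}.
\]
Since $C\kappa^3\leq K$ for large $n$, this proves part 2.

If $x$ and $z$ are consecutive vertices, then $T(x,z)=0$, and \eqref{eq:dev} forces $\la v\ra\leq C\kappa^3$. The last display then gives $\|v\|_\infty\leq C\kappa^3\leq K$, which is part 1.

\end{document}
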